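# The leverage threshold for asymptotic normality in robust regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a linear model with $p$ parameters, a fixed design with maximal leverage $h$, and symmetric errors. Huber suggested that $h\to0$ might suffice for the asymptotic normality of robust M-estimators, as it does for least squares. We show that exactly one logarithm is missing. If $h\to0$ and $h\log p$ stays below a small constant, every linear contrast has the classical normal limit. This needs no other design condition and no moments. It holds for the global minimizer of a bounded non-convex loss with any consistent scale estimate, hence for S- and MM-estimators. If $h\log p$ may be a large constant, the conclusion fails, even with Gaussian errors and Huber's or Tukey's loss. For balanced designs the threshold is $n\asymp p\log p$. The previous conditions were $n\gg p^{3/2}\log n$ for monotone estimators and $n\gg p^3$ for S- and MM-estimators.

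## 1. Introduction

Let $Y_i=x_i^\top\beta_0+u_i$, $1\le i\le n$. The $n\times p$ matrix $X$ with rows $x_i^\top$ is deterministic and has rank $p=p_n$. The errors are i.i.d. with a fixed law $F$. Given a loss $\rho$ with derivative $\psi$ and a scale estimate $\hat s$, the M-estimator is
$$\hat\beta\in\arg\min_{\beta\in\mathbb R^p}\ \sum_{i=1}^n\rho\Big(\frac{Y_i-x_i^\top\beta}{\hat s}\Big).\tag{1}$$
The leverages are $h_i=x_i^\top(X^\top X)^{-1}x_i$, and $h=\max_ih_i\ge p/n$. A sequence of designs is *balanced* if $h=O(p/n)$.

### 1.1 Previous results

All least squares contrasts are asymptotically normal if $h\to0$ and $F$ has finite variance [9]. For robust estimators, Huber [10, §7.4] suggested that $h\to0$ might again be enough when both $\rho$ and $F$ are symmetric. The main sufficient conditions known for fixed designs are the following.

| Source | Estimator | Condition | Balanced case |
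|---|---|---|---|
| Huber [9] | monotone $\psi$ | $hp^2\to0$ | $n\gg p^3$ |
| Yohai–Maronna [23] | monotone $\psi$ | $hp^{3/2}\to0$ | $n\gg p^{5/2}$ |
| Portnoy [19] | monotone $\psi$, or some root | several design conditions | $n\gg(p\log n)^{3/2}$ |
| Mammen [17] | monotone $\psi$, or some root | $hn^{1/3}(\log n)^{2/3}\to0$ | $n\gg p^{3/2}\log n$ |
| Smucler [20] | global minimizer, bounded $\rho$ | $hp^2\to0$ and five more design conditions | $n\gg p^3$ |

"Some root" means that for non-convex $\rho$ the result concerns a suitable solution of the estimating equations, which need not solve (1). High-breakdown estimators are defined by global minimization, so such results do not cover them. The analyses of the global minimizer in [5, 20] assume that all large subsets of the design are well conditioned.

Results with $p$ proportional to $n$ need more structure. For convex losses and random designs, see [7, 8, 16]. Non-convex losses are treated for Gaussian designs in [18] and for rotationally invariant designs in [15]. Lei, Bickel and El Karoui [14] treat fixed designs. They assume a strongly convex loss, which excludes bounded $\psi$, as well as light-tailed errors and conditions coupling the design to leave-one-predictor-out residuals.

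### 1.2 Results

Fix $s_0>0$ and assume the following.

**(A1)** $F$ is symmetric about $0$, and $\rho$ is even.

**(A2)** $\psi$ is bounded, $\psi'$ is Lipschitz, and $(1+|t|)(|\psi'(t)|+|\psi''(t)|)$ is essentially bounded. Also $b=\mathbb E\psi'(u_1/s_0)>0$ and $\mathbb E\psi^2(u_1/s_0)>0$.

**(A3)** Either $\rho$ is convex, or $\rho$ is bounded and nondecreasing in $|t|$ and $t\mapsto\mathbb E\rho((u_1-t)/s_0)$ has its unique minimum at $0$.

For $a\in\mathbb R^p\setminus\{0\}$ put $\nu_a^2=a^\top(X^\top X)^{-1}a$ and $w=X(X^\top X)^{-1}a/\nu_a$.

**Theorem 1.** *Assume (A1)–(A3). There are $c_*,C>0$, depending only on $(\rho,F,s_0)$, with the following property. Take any sequence of designs with*
$$h\to0,\qquad\limsup h\log p\le c_*.\tag{2}$$
*Let $\hat s$ be any random variable with $\Pr(|\hat s/s_0-1|\le\varepsilon_n)\to1$, where $\varepsilon_n\to0$.*

*(i) With probability tending to one, (1) has exactly one solution, and it satisfies*
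$$\max_i|x_i^\top(\hat\beta-\beta_0)|\le C\sqrt{h\log(8p/h)}.$$
*Moreover $\|X(\hat\beta-\beta_0)\|=O_P(\sqrt p)$.*

*(ii) For every deterministic sequence $a=a_n\neq0$,*
$$\frac{a^\top(\hat\beta-\beta_0)}{\nu_a}=\frac{s_0}{b}\sum_{i=1}^nw_i\,\psi\Big(\frac{u_i}{s_0}\Big)+O_P(\sqrt h+\varepsilon_n)\ \xrightarrow{d}\ N\Big(0,\frac{s_0^2\,\mathbb E\psi^2(u_1/s_0)}{b^2}\Big).$$

*If $\hat s\equiv s_0$, the factor $1+|t|$ in (A2) may be dropped.*

Every consistent $\hat s$ qualifies, for a suitable $\varepsilon_n$. By (i), the mean squared difference between residuals and errors is $O_P(p/n)$. So the usual plug-in variance estimate is consistent, and the usual confidence intervals are asymptotically valid.

**Corollary 2.** *Let $F$ have an even density that is nonincreasing in $|t|$ and strictly decreasing in $|t|$ near $0$. Under (2), the conclusions of Theorem 1 hold for the S- and MM-estimators based on Tukey's bisquare loss.*

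Theorem 1 contains the normality theorem of [20], whose hypotheses imply (A1)–(A3) and $hp^2\to0$. Huber's own $\psi$ has corners, so it is treated separately.

**Theorem 3.** *Let $\psi(t)=\max(-\kappa,\min(t,\kappa))$ with $\kappa>0$, let $\hat s\equiv s_0$, and let $F$ have an even, continuous, positive density. Then the conclusions of Theorem 1 hold, with remainder $O_P(h^{1/6})$ in (ii).*

The logarithm in (2) cannot be removed.

**Theorem 4.** *Let $F=N(0,1)$. In each case below there are designs with $h\to0$, $h\le3p/n$ and $h\log p=O(1)$, and deterministic vectors $a$, such that $|a^\top(\hat\beta-\beta_0)|/\nu_a\to\infty$ in probability.*

*(a) $\rho$ is even and convex, $\hat s\equiv1$, and $\psi$ is continuous, positive on $(0,\infty)$ and constant on some $[\kappa,\infty)$. In this case a rescaling of $a^\top(\hat\beta-\beta_0)$ converges in law to a random sign, whichever minimizer is chosen. So no centring and scaling gives a non-degenerate normal limit.*

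*(b) $\rho$ is continuous, bounded, non-constant and nondecreasing in $|t|$, $\hat s\to s_0$ in probability, and $\hat\beta$ is any measurable choice of minimizer.*

Case (a) includes Huber's loss and smooth versions of it. Thus Huber's suggestion is false as stated, and true with $h\log(2p)$ in place of $h$. The threshold concerns the worst case over designs. We determine its order, not its constant.

### 1.3 Method

The proof has two parts.

First, we condition on the magnitudes $|u_i|$ and regard a local root as an odd function of the signs of the errors. The matrix of its responses to single sign flips has bounded operator norm (Lemma 6), which gives dimension-free concentration. Gradient inequalities were applied to fixed-design M-estimators in [14]. The discrete form used here requires no regularity of $F$.

Second, we exclude all other minimizers using only the leverage. For this we prove a covering theorem for clipped subspaces (Theorem 7), a real analogue of Karger's bound on the number of small cuts [12]. Related estimates for the Tukey loss appear in [4, 11], with extra factors that would lose the threshold here.

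## 2. Notation and tools

By a change of coordinates, take $\beta_0=0$, $s_0=1$ and $X^\top X=I$. Let $V\subset\mathbb R^n$ be the column space of $X$, and $P=XX^\top$ the projection onto it. Then $\sum h_i=p$, and $|v_i|\le\sqrt{h_i}\|v\|$ for $v\in V$. The standardized contrast is $\langle w,X\hat\beta\rangle$, where $w$ is a unit vector in $V$. Put
$$\lambda=\log(8p/h)>2,\qquad\omega=\sqrt{h\lambda}.$$
Under (2), $\omega^2\le2c_*$ eventually, so we may assume that $\omega$ is below any given constant.

Scalar functions act on vectors coordinatewise, and $\tau_M$ denotes clipping to $[-M,M]$. The vector $v1_T$ equals $v$ on $T$ and $0$ elsewhere. The norm $\|\cdot\|$ is the Euclidean or operator norm. The constants $c,C$ depend only on $(\rho,F)$, and they are absolute in §4. "W.h.p." means with probability tending to one.

We use four standard inequalities.

**(T1) Matrix Bernstein** [21]. If the $\xi_i$ are independent and centred, $|\xi_i|\le K$ and $\omega\le1$, then $\|P\operatorname{diag}(\xi)P\|\le2K\omega$ with probability at least $1-h$. (The summands $\xi_ix_ix_i^\top$ have norm at most $Kh$ and total variance at most $K^2h$.)

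**(T2) Moment Efron–Stein inequality** [2, Theorem 2]. For $f$ on $\{\pm1\}^n$ with the uniform measure, let $(\nabla f)_i$ be the change in $f$ when the $i$th sign is flipped. For $q\ge2$,
$$\|f-\mathbb Ef\|_{L^q}\le C\sqrt q\,\big\|\,\|\nabla f\|\,\big\|_{L^q}.$$

**(T3) Convex concentration** [3, Theorem 6.10]. If $f$ is a convex 1-Lipschitz function of independent variables in $[-K,K]$, then $\Pr(f>\mathbb Ef+t)\le e^{-t^2/(8K^2)}$.

**(T4) Geometric Brascamp–Lieb inequality** [1]. Suppose unit vectors $\theta_i$ and weights $c_i>0$ satisfy $\sum c_i\theta_i\theta_i^\top=I$. Then for integrable $f\ge0$,
$$\int\prod_if(\langle\theta_i,g\rangle)^{c_i}\,dg\le\Big(\int f\Big)^{\sum c_i}.$$

## 3. The root near the true parameter

Let $I_n=[1-\varepsilon_n,1+\varepsilon_n]$. For $s\in I_n$ set
$$\rho_s(t)=s^2\rho(t/s),\qquad\psi_s=\rho_s',\qquad L_s(v)=\sum_i\rho_s(u_i-v_i).$$
Then $X\hat\beta$ minimizes $L_{\hat s}$ over $V$. By (A2), $\psi_s(t)$ and $\psi_s'(t)$ are bounded and Lipschitz in $(s,t)$. This is the only use of the factor $1+|t|$, which is therefore not needed when $\varepsilon_n=0$.

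Let $\mathcal A$ be the event $\|P\operatorname{diag}(\psi'(u)-b)P\|\le b/4$. It depends only on the magnitudes $|u_i|$, and it holds w.h.p. by (T1).

**Proposition 5.** *Assume (A1), (A2) and (2). On $\mathcal A$ there are random vectors $\tilde v_s\in V$ and $\Psi_s\in V^\perp$, for $s\in I_n$, with the following properties.*

*(a) W.h.p., for all $s\in I_n$, we have $\|\tilde v_s\|_\infty\le C\omega$ and $\Psi_s=\psi_s(u-\tilde v_s)$, and the Hessian of $L_s|_V$ at $\tilde v_s$ is positive definite. Also $\sup_s\|\tilde v_s\|=O_P(\sqrt p)$.*

*(b) There is a random variable $\zeta=O_P(\sqrt h)$ such that, for all deterministic unit $y\in\mathbb R^n$ and all $q\ge\lambda$,*
$$\Pr\Big(\mathcal A,\ \sup_s|\langle y,\Psi_s\rangle|>C\sqrt q+\zeta\Big)\le e^{-q}.$$

*(c) For deterministic unit $w\in V$,*
$$\sup_s\big|\langle w,\tilde v_s\rangle-b^{-1}\langle w,\psi(u)\rangle\big|=O_P(\sqrt h+\varepsilon_n).$$

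### 3.1 A strongly convex surrogate

Let $\delta_0>0$ be a small constant. Let $\chi$ be the odd piecewise linear function with $\chi(t)=t$ on $[0,\delta_0]$, $\chi(t)=2\delta_0-t$ on $[\delta_0,2\delta_0]$, and $\chi=0$ beyond. Define
$$d_s(u,t)=\psi_s'(u-\chi(t)),\qquad g_s(u,t)=\psi_s(u)-\int_0^td_s(u,r)\,dr,\qquad\xi_s(u,t)=g_s(-u,t)-g_s(u,t).$$
These functions have three properties.

* $g_s(u,t)=\psi_s(u-t)$ for $|t|\le\delta_0$, and $g_s(-u,-t)=-g_s(u,t)$ everywhere.
* $|d_s(u,t)-\psi'(u)|\le b/4$ everywhere, if $\delta_0$ is small and $n$ is large.
* $d_s$ and $\xi_s$ are bounded and Lipschitz in $(s,t)$, uniformly in $u$. For $\xi_s$, note that $d_s(-u,r)=d_s(u,r)$ when $|r|\ge2\delta_0$, because $\psi_s'$ is even.

On $\mathcal A$, every diagonal $D$ with $|D_{ii}-\psi'(u_i)|\le b/4$ satisfies $X^\top DX\succeq(b/2)I$. Hence $v\mapsto-Pg_s(u,v)$ is the gradient of a $(b/2)$-strongly convex function on $V$. Let $\tilde v_s$ be its unique zero, and put $\Psi_s=g_s(u,\tilde v_s)$. Strong convexity gives
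$$\|v-\tilde v_s\|\le(2/b)\|Pg_s(u,v)\|\qquad(v\in V).\tag{3}$$

For the rest of §3, $L^q$ norms are conditional on magnitudes for which $\mathcal A$ holds. The signs of the $u_i$ are then independent and uniform. Both $\tilde v_s$ and $\Psi_s$ are odd functions of $u$, so they have conditional mean zero.

### 3.2 Sign flips

Let $u^{(i)}$ be $u$ with its $i$th sign flipped. Let $\Delta_s$ be the $n\times n$ matrix with columns $\tilde v_s(u^{(i)})-\tilde v_s(u)$. Put
$$D_s=\operatorname{diag}d_s(u,\tilde v_s),\qquad\Xi_s=\operatorname{diag}\xi_s(u,\tilde v_s),\qquad Q_s=X(X^\top D_sX)^{-1}X^\top.$$

**Lemma 6.** *On $\mathcal A$, for small $h$, we have $\|\Delta_s-Q_s\Xi_s\|\le Ch$. Both $\Delta_s$ and the matrix with columns $\Psi_s(u^{(i)})-\Psi_s(u)$ have norm at most $C$.*

*Proof.* Drop $s$, and write $\Delta^i$ for the $i$th column of $\Delta$. By the mean value theorem,
$$\Psi(u^{(i)})-\Psi(u)=\xi_i'e_i-\bar D^{(i)}\Delta^i,\qquad\xi_i'=\xi(u_i,\tilde v_i+\Delta_{ii}),\tag{4}$$
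where $\bar D^{(i)}$ is diagonal and its $j$th entry is an average of $d(u_j,\cdot)$ between $\tilde v_j$ and $\tilde v_j+\Delta_{ji}$. The left side lies in $V^\perp$, so $X^\top\bar D^{(i)}\Delta^i=\xi_i'x_i$. Since $\Delta^i\in V$, this gives $\|\Delta^i\|\le C\sqrt h$, and then $|\Delta_{ii}|\le Ch$. Thus $\Xi'=\operatorname{diag}(\xi_i')$ satisfies $\|\Xi'-\Xi\|\le Ch$.

Let $E$ be the matrix with columns $(\bar D^{(i)}-D)\Delta^i$. Then
$$\Delta=Q(\Xi'-E),\qquad|E_{ji}|\le C\Delta_{ji}^2.$$
The absolute column sums of $E$ are at most $Ch$. Its $j$th absolute row sum is at most
$$C\|\Delta^\top e_j\|^2=C\|\Delta^\top Pe_j\|^2\le Ch\|\Delta\|^2.$$
The operator norm is at most the geometric mean of the largest row sum and the largest column sum, so $\|E\|\le Ch\|\Delta\|$. Therefore $\|\Delta\|\le C+Ch\|\Delta\|$. For small $h$ this gives $\|\Delta\|\le C$ and $\|E\|\le Ch$. Finally, the matrix with columns (4) is $\Xi'-D\Delta-E$. ∎

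### 3.3 Proof of Proposition 5

Lemma 6 and (T2) give, for $q\ge2$ and deterministic $y$,
$$\|\langle y,\tilde v_s\rangle\|_{L^q}\le C\sqrt q\,\|Py\|,\qquad\|\langle y,\Psi_s\rangle\|_{L^q}\le C\sqrt q\,\|y\|.\tag{5}$$
Since $\sum_jh_j^{\lambda/2}\le h^{\lambda/2}p/h$, any random vector $z$ satisfies the implication
$$\|z_j\|_{L^\lambda}\le K\sqrt{\lambda h_j}\ \text{ for all }j\quad\Longrightarrow\quad\big\|\,\|z\|_\infty\big\|_{L^\lambda}\le eK\omega.\tag{6}$$

**Reduction to a grid.** Let $\mathcal G=I_n\cap(1+(h/p)\mathbb Z)$. It has at most $e^\lambda$ points. So taking a maximum over $\mathcal G$ costs at most a factor $e$ in $L^q$ when $q\ge\lambda$. Set
$$Z=\|P\psi(u)\|+\Big(\int_{I_n}\|P\,\partial_s\psi_s(u)\|^2ds\Big)^{1/2}.$$
The functions $\psi$ and $\partial_s\psi_s$ are odd and bounded, so $\mathbb EZ^2\le Cp$. Also $\|P(\psi_s(u)-\psi_{s'}(u))\|\le Z|s-s'|^{1/2}$. Taking $v=0$ in (3) gives $\sup_s\|\tilde v_s\|\le CZ$.

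Next, $g_s(u,t)-g_{s'}(u,t)=\psi_s(u)-\psi_{s'}(u)+O(|s-s'||t|)$. Taking $v=\tilde v_{s'}$ in (3) therefore gives, for $|s-s'|\le h/p$,
$$\|\tilde v_s-\tilde v_{s'}\|+\big\|(\Psi_s-\psi_s(u))-(\Psi_{s'}-\psi_{s'}(u))\big\|\le\zeta:=CZ\sqrt{h/p}=O_P(\sqrt h).\tag{7}$$

**Proof of (a).** By (5), (6) and Markov's inequality, $\max_{\mathcal G}\|\tilde v_s\|_\infty\le C\omega$ with conditional probability at least $1-e^{-\lambda}$. Since $\sqrt h=o(\omega)$, (7) extends this bound to $I_n$ w.h.p. When $C\omega<\delta_0$, the surrogate score and the true score agree near $\tilde v_s$. This proves (a).

**Proof of (b).** By (7),
$$\sup_s|\langle y,\Psi_s\rangle|\le\zeta+\max_{s\in\mathcal G}|\langle y,\Psi_s\rangle|+\int_{I_n}|\langle y,\partial_s\psi_s(u)\rangle|\,ds.$$
The last two terms have $L^q$ norm at most $C\sqrt q$, by (5) and (T2). Apply Markov's inequality.

**Proof of (c) at $s=1$.** Drop $s$, and let $R=\langle w,\tilde v\rangle-b^{-1}\langle w,\psi(u)\rangle$. It has conditional mean zero, and
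$$\nabla R=\Delta^\top w+2b^{-1}\operatorname{diag}(\psi(u))\,w.$$
We have $\Xi_{ii}=-2\psi(u_i)+O(|\tilde v_i|)$ and $D_{ii}=\psi'(u_i)+O(|\tilde v_i|)$. Since $QDw=w$, we also have $Qw-w/b=b^{-1}QP(bI-D)w$. With Lemma 6, these give
$$\|\nabla R\|^2\le C\Big(h^2+\sum_iw_i^2\tilde v_i^2+\|P\operatorname{diag}(\psi'(u)-b)\,w\|^2\Big).$$
The middle term has conditional mean at most $Ch$ by (5). The last term has unconditional mean $\operatorname{Var}(\psi'(u_1))\sum_ih_iw_i^2\le Ch$. So (T2) gives $\mathbb E[1_{\mathcal A}R^2]\le Ch$.

**Uniformity in $s$.** Fix $s,s'\in I_n$ and put $T=\|\tilde v_s-\tilde v_{s'}\|_\infty$. Lemma 6 and the identity $Q_s-Q_{s'}=Q_s(D_{s'}-D_s)Q_{s'}$ give
$$\|\Delta_s-\Delta_{s'}\|\le C(h+|s-s'|+T).$$
By (T2) and (6), $\|T\|_{L^\lambda}\le C\omega(h+|s-s'|+\|T\|_{L^\lambda})$. The norm is finite because there are finitely many sign vectors. For $C\omega\le1/2$ we conclude that $\|T\|_{L^\lambda}\le h+|s-s'|$.

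Put $U_s=\langle w,\tilde v_s\rangle$. Applying (T2) again,
$$\|U_s-U_{s'}\|_{L^q}\le C\sqrt q\,(h+|s-s'|),\qquad2\le q\le\lambda.\tag{8}$$
Let $\mathcal G'=I_n\cap(1+h\mathbb Z)$. Summing (8) with $q=2$ over its at most $2\varepsilon_n/h$ consecutive increments gives $\max_{\mathcal G'}|U_s-U_1|=O_P(\varepsilon_n)$.

Each point of $\mathcal G$ is within $h$ of a point of $\mathcal G'$. By (8) with $q=\lambda$, the largest corresponding increment is $O_P(h\sqrt\lambda)=O_P(\sqrt h)$. Finally, (7) passes from $\mathcal G$ to $I_n$. ∎

If $\rho$ is convex, (a) shows that $\tilde v_s$ is the unique minimizer of $L_s$ on $V$. Since $\max_i|w_i|\le\sqrt h\to0$, part (c) and Lindeberg's theorem prove Theorem 1 in this case. For bounded $\rho$, it remains to prove that $\tilde v_s$ is the unique global minimizer.

## 4. A covering theorem for clipped subspaces

This section is deterministic and holds for any design. Write $\tau=\tau_1$, fix $k\ge1/h$, and let
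$$K=\{v\in V:\|\tau(v)\|^2\le k\}.$$
In general $K$ is neither convex nor bounded.

**Theorem 7.** *For $0<\eta\le1$ there is a list of at most $\exp(C\eta^{-2}\omega^2k)$ pairs $(y^0,W)$, where $y^0\in\tau(K)$ and $W\subset\mathbb R^n$ is a subspace of dimension at most $2hk$, with the following property. For every $y\in\tau(K)$ there is a pair in the list such that*
$$y=y^0+z+\ell+e,$$
*where*
$$z\in V,\ \ \|z\|_\infty\le\eta;\qquad\ell\in W,\ \ \|\ell\|\le\eta\sqrt k;\qquad\|e\|\le\eta\sqrt k,\ \ \|e\|_1\le\eta k.$$

For $v\in K$ let $S(v)=\{i:|v_i|>1\}$, and put $d=\min(p,hk)\ge1$. Then
$$|S(v)|\le k,\qquad\sum_{i\notin S(v)}v_i^2\le k,\qquad\sum_{i\in S(v)}h_i\le d,\qquad d\log(2pk)\le3\omega^2k.\tag{9}$$
For the last bound, use $\log(2pk)\le2\lambda$ if $hk\le p$, and $p\log(2pk)\le2p\lambda+p\log(hk/p)$ otherwise.

### 4.1 Locating the very large coordinates

Put $r=2p\sqrt k$ and $R=2r+1$. Say that $t\in\{-1,0,1\}^n$ *fits* $v$ if $t_iv_i>1$ whenever $t_i\ne0$, and $|v_i|\le R$ whenever $t_i=0$.

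**Lemma 8.** *There is a family of at most $\exp(C\omega^2k)$ vectors $t$ such that every $v\in K$ is fitted by one of them.*

*Proof.* **Few coordinates are ever large.** Let $U$ be the set of $i$ such that $|v_i|>p$ for some $v\in K$, and choose one witness $v$ for each $i\in U$. Among the witnesses, choose a basis $v^1,\dots,v^m$ of their span with maximal volume. By Cramer's rule, each witness is a combination of these $m\le p$ vectors with coefficients in $[-1,1]$. Hence $U\subset\bigcup_jS(v^j)$, and $|U|\le pk$. (A statement of this kind appears in [4].)

**A random interpolation.** We use volume sampling, as in [6]. Draw a set $B$ of $p$ rows with probability $\det(X_B)^2$. By Cauchy–Binet these probabilities sum to one, and $\Pr(j\notin B)=\det(I-x_jx_j^\top)=1-h_j$.

For $j\in B$, let $q^{B,j}\in V$ be the vector equal to $1$ at $j$ and $0$ on $B\setminus\{j\}$. For $i\notin B$, Cramer's rule gives $(q_i^{B,j})^2=\det(X_{B-j+i})^2/\det(X_B)^2$. Each $p$-set avoiding $j$ has the form $B-j+i$ in at most $p$ ways, so
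$$\mathbb E\big[1_{\{j\in B\}}\|q^{B,j}\|^2\big]\le h_j+p(1-h_j)\le p.$$

Fix $v\in K$. Then $v=\sum_{j\in B}v_jq^{B,j}$. Let $v'$ be the part of this sum with $j\in S(v)$. By (9) and Cauchy–Schwarz, $\mathbb E|B\cap S(v)|\le d$ and $\mathbb E\|v-v'\|^2\le p^2k$. So with probability at least $1/2$,
$$|B\cap S(v)|\le4d\quad\text{and}\quad\|v-v'\|\le r.\tag{10}$$
Define $t(v')_i=\operatorname{sign}(v_i')$ if $i\in U$ and $|v_i'|>r+1$, and $t(v')_i=0$ otherwise. Under (10), $t(v')$ fits $v$.

**Counting.** Let $\mathcal T_B$ consist of all $t(v')$, where $v'$ is any combination of at most $4d$ of the vectors $q^{B,j}$. Such $v'$ lie in at most $(p+1)^{4d}$ subspaces, each of dimension at most $4d$. On each subspace, $t(v')$ is determined by the signs of at most $2pk$ affine functions. Since $N$ affine functions on $\mathbb R^m$ have at most $(2N+1)^m$ sign patterns,
$$|\mathcal T_B|\le\big((p+1)(4pk+1)\big)^{4d}.$$

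Whether a vector supported in $U$ fits $v\in K$ depends only on the positions of the $v_i$, $i\in U$, relative to $\pm1$ and $\pm R$. So there are at most $5^{pk}$ types of $v$. Draw $\lceil3pk\rceil$ independent sets $B$. A given type is fitted by no member of the resulting families $\mathcal T_B$ with probability at most $8^{-pk}$. Hence for some outcome their union fits every type. Its size is at most $\exp(C\omega^2k)$ by (9). ∎

### 4.2 Proof of Theorem 7

Fix $t$ from Lemma 8, and let $T$ be its support. It suffices to cover $\tau(K_t)$, where $K_t$ is the set of $v\in K$ fitted by $t$. For such $v$ we have $T\subset S(v)$ and $\|v1_{T^c}\|\le R\sqrt k$.

Let $V_T=\{v1_{T^c}:v\in V\}$. If $V_T=\{0\}$, then $\tau(K_t)$ has at most one point, so assume otherwise. Let $P'$ be the projection onto $V_T$, and $h_i'=P'_{ii}$. The formula $h_i=\max_{v\in V}v_i^2/\|v\|^2$ shows that $h_i'\ge h_i$ for $i\notin T$. Hence, for $v\in K_t$,
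$$\sum_{i\in S(v)}h_i'\le p-\sum_{i\notin S(v)}h_i\le d.\tag{11}$$

**A convex body.** Let $\beta_j$ be orthonormal eigenvectors of $\sum_{i\in T}x_ix_i^\top$, with eigenvalues $\alpha_j\in[0,1]$. Then $\sum\alpha_j\le hk$. The vectors
$$f_j=(1-\alpha_j)^{-1/2}(X\beta_j)1_{T^c},\qquad\alpha_j<1,$$
form an orthonormal basis of $V_T$. Let $W$ be the span of those with $\alpha_j>1/2$, and let $\Pi$ be the projection onto $W$. Then $\dim W\le2hk$.

Define $J:V_T\to V$ by $Jf_j=(1-\alpha_j)^{-1/2}X\beta_j$ if $\alpha_j\le1/2$, and $J=0$ on $W$. Then
$$\|J\|\le\sqrt2,\qquad g=\Pi g+(Jg)1_{T^c}\quad(g\in V_T).\tag{12}$$
Consider the symmetric convex set
$$\mathcal B=\{g\in V_T:\ \|Jg\|_\infty\le3\omega,\ \ \|\Pi g\|\le4\sqrt{hk},\ \ \|g\|\le3\sqrt p\}.$$
Its standard Gaussian measure in $V_T$ is at least $1/2$. Indeed, the last two constraints fail with probability at most $1/8$ and $1/9$. Since $(Jg)_i$ has variance at most $2h_i$, the first fails with probability at most
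$$\sum_i2e^{-2\lambda h/h_i}\le\sum_i2(h_i/h)e^{-2\lambda}\le1/32.$$

**A measure that charges every relevant translate.** We adapt the Gaussian shift proof of the dual Sudakov inequality [13, §3.3]. A Gaussian measure gives too little mass to translates with large coordinates, so we add a flat component in each coordinate. The Brascamp–Lieb inequality controls the total mass.

Let $\gamma=\omega/\eta$ and $A=\gamma R\sqrt k+3\sqrt p$. With $\varphi$ the standard normal density, put
$$f=\varphi+(2pA)^{-1}1_{[-A,A]},\qquad G(g)=\prod_{i:\,h_i'>0}f\big(g_i/\sqrt{h_i'}\big)^{h_i'}\quad(g\in V_T).$$
The unit vectors $\theta_i=P'e_i/\sqrt{h_i'}$ satisfy $\sum h_i'\theta_i\theta_i^\top=I$ on $V_T$. So (T4) gives
$$\int_{V_T}G\le(1+1/p)^p\le e.\tag{13}$$

Let $v\in K_t$, $a=\gamma v1_{T^c}$ and $g\in\mathcal B$. For $i\notin S(v)$ use $f\ge\varphi$ and the identity $\sqrt{\varphi(x+y)\varphi(x-y)}=e^{-x^2/2}\varphi(y)$. For $i\in S(v)$ we have $|a_i\pm g_i|/\sqrt{h_i'}\le\|a\pm g\|\le A$. At these two points $f$ is at least $(2pA)^{-1}\ge(2pA)^{-1}\varphi(g_i/\sqrt{h_i'})$. By (9) and (11),
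$$\sqrt{G(a+g)G(a-g)}\ \ge\ e^{-\gamma^2k/2}(2pA)^{-d}\prod_i\varphi\big(g_i/\sqrt{h_i'}\big)^{h_i'}.$$
The last product is the standard Gaussian density on $V_T$. Also $\log(2pA)\le C\log(2pk/\eta)$. The symmetry of $\mathcal B$, the AM–GM inequality and (9) now give
$$\int_{a+\mathcal B}G\ \ge\ \tfrac12e^{-\gamma^2k/2}(2pA)^{-d}\ \ge\ \exp(-C\eta^{-2}\omega^2k).\tag{14}$$

**The cover.** Choose a maximal family of points $v^0\in K_t$ whose translates $\gamma v^01_{T^c}+\mathcal B$ are disjoint. By (13) and (14), it has at most $\exp(C\eta^{-2}\omega^2k)$ members. By maximality, for each $v\in K_t$ some member $v^0$ satisfies
$$g:=(v-v^0)1_{T^c}\in(2/\gamma)\mathcal B.$$
Set $y^0=\tau(v^0)$, $z=Jg$, $\ell=\Pi g$ and $e=\tau(v)-y^0-z-\ell$. Then $\|z\|_\infty\le6\eta$ and $\|\ell\|\le6\eta\sqrt k$.

For $i\in T$ we have $\tau(v_i)=y_i^0=t_i$, so $e_i=-z_i$. For $i\notin T$, (12) gives $z_i+\ell_i=v_i-v_i^0$. Since $\tau$ is monotone and 1-Lipschitz, it follows that $|e_i|\le|z_i|+|\ell_i|$ for all $i$. Moreover $e$ is supported in $S(v)\cup S(v^0)$, a set of size at most $2k$. Thus $\|e\|\le C\eta\sqrt k$ and $\|e\|_1\le C\eta k$. Replacing $\eta$ by $\eta/C$ finishes the proof. ∎

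## 5. The root is the global minimizer

Let $\rho$ be bounded, as in (A3). We prove that there are constants $M,\mu>0$ such that w.h.p.
$$L_s(\tilde v_s+v)-L_s(\tilde v_s)\ \ge\ \frac\mu4\,\|\tau_M(v)\|^2\qquad\text{for all }v\in V,\ s\in I_n.\tag{15}$$
Together with Proposition 5, this completes the proof of Theorem 1.

**Step 1: a lower bound involving only the clipped vector.** The function $\mathcal R(t)=\mathbb E[\rho(u_1-t)-\rho(u_1)]$ is even, continuous and positive for $t\neq0$. It has $\mathcal R''(0)=b$, and it tends to its supremum at $\pm\infty$. Hence $\mathcal R(t)\ge c_1\min(t^2,1)$ for some $c_1>0$.

Put $\pi(u)=\sup\rho-\inf_{|t|\ge M}\rho(u-t)$. By dominated convergence, we can fix $M\ge1$ with $\mathbb E\pi(u_1)\le c_1/2$. Define
$$m(u,t)=\int_0^1(1-x)\psi'(u-xt)\,dx-\frac{\pi(u)}{M^2}.$$
This function is bounded and Lipschitz in $t$, uniformly in $u$. By Taylor's formula, the integral has mean $\mathcal R(t)/t^2$. So $\mathbb Em(u_1,t)\ge\mu:=c_1/(2M^2)$ for $|t|\le M$.

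For real $u,r,t$ and $y=\tau_M(t)$, we claim that
$$\rho_s(r-t)-\rho_s(r)\ge-\psi_s(r)y+y^2\Big[m(u,y)-C\big(|r-u|+|s-1|+\|\rho_s-\rho\|_\infty\big)\Big].\tag{16}$$
For $|t|\le M$ this follows from Taylor's formula. For $|t|>M$, apply Taylor's formula to $\rho_s(r-y)$, and use $y^2=M^2$ together with
$$\rho_s(r-t)-\rho_s(r-y)\ge-\pi(u)-C|r-u|-2\|\rho_s-\rho\|_\infty.$$

We have $\sup_{s\in I_n}\|\rho_s-\rho\|_\infty\to0$, because $\rho$ is continuous with finite limits at $\pm\infty$. Write
$$\bar m(u,t)=m(u,t)-\mathbb Em(u_1,t),\qquad\Gamma(y)=\sum_i\bar m(u_i,y_i)y_i^2.$$
Sum (16) with $r=u_i-\tilde v_{s,i}$, and use Proposition 5(a). For small $\omega$, w.h.p.,
$$L_s(\tilde v_s+v)-L_s(\tilde v_s)\ge\tfrac34\mu\|y\|^2-\langle\Psi_s,y\rangle+\Gamma(y),\qquad y=\tau_M(v).$$
It remains to prove that w.h.p., for all $v\in V$ and $s\in I_n$,
$$|\langle\Psi_s,y\rangle|+|\Gamma(y)|\le\tfrac12\mu\|y\|^2.\tag{17}$$

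Let $\Lambda=\operatorname{diag}\bar m(u,0)$. We work on the event where $\mathcal A$ and the conclusions of Proposition 5(a) hold, $\zeta\le1$, and $\|P\Lambda P\|\le C\omega$. By (T1), it has probability tending to one.

**Step 2: small $v$.** Suppose $\|v\|_\infty\le\delta\le1$. Then $y=v\in V$, so $\langle\Psi_s,y\rangle=0$. Also $|\Gamma(y)|\le C(\omega+\delta)\|y\|^2$. Fix $\delta$ small enough that (17) holds for these $v$ whenever $\omega$ is small.

**Step 3: a union bound for the remaining $v$.** Suppose $\|v\|_\infty>\delta$. The vector $v'=\delta v/\|v\|_\infty$ lies in $V$ and satisfies $|v_i'|\le|y_i|$. Hence $\|y\|^2\ge\|v'\|^2\ge\delta^2/h$. So for some $k\in\{2^j/h:j\ge0\}$,
$$\delta^2k/2\le\|y\|^2\le k.\tag{18}$$

Let $\eta\in(0,1]$ be a constant, chosen at the end. The constants $c,C$ below do not depend on it. Apply Theorem 7 to $v/M$ with accuracy $\eta/M$, and multiply by $M$. This gives a deterministic list of at most $\exp(C\eta^{-2}\omega^2k)$ pairs $(y^0,W)$, with $\|y^0\|_\infty\le M$ and $\|y^0\|\le M\sqrt k$. Every $y$ satisfying (18) has a decomposition $y=y^0+z+\ell+e$ with the bounds stated in that theorem. The triangle inequality gives $\|z\|\le(M+3)\sqrt k$.

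For each pair, fix a $\tfrac12$-net $\mathcal N$ of the unit sphere of $W+\mathbb Ry^0$, with $|\mathcal N|\le5^{2hk+1}$. Consider the three inequalities
$$|\Gamma(y^0)|\le\eta k,\qquad\|P\Lambda y^0\|\le\eta\sqrt k,\qquad\max_{x\in\mathcal N}\sup_s|\langle x,\Psi_s\rangle|\le\eta\sqrt k+\zeta.\tag{19}$$

* The first fails with probability at most $2e^{-c\eta^2k}$, by Hoeffding's inequality and $\sum_i(y_i^0)^4\le M^4k$.
* The second fails with probability at most $e^{-c\eta^2k}$ for large $n$, by (T3). Indeed, $\|P\Lambda y^0\|$ is a convex $M$-Lipschitz function of the diagonal of $\Lambda$, with mean at most $C\sqrt{hk}$.
* The third fails on $\mathcal A$ with probability at most $5^{2hk+1}e^{-c\eta^2k}$. This is Proposition 5(b) with $q=c\eta^2k$, which is at least $\lambda$ when $\omega^2\le c\eta^2$.

If $\omega$ is small enough in terms of $\eta$, the total failure probability over all pairs and all $k$ is at most
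$$\sum_{j\ge0}C\exp\big\{(C\eta^{-2}\omega^2-c\eta^2)\,2^j/h\big\}\longrightarrow0.$$
So we may assume that (19) always holds.

**Step 4: conclusion.** We have $\langle\Psi_s,z\rangle=0$ and $|\langle\Psi_s,e\rangle|\le C\|e\|_1\le C\eta k$. By (19), the projection of $\Psi_s$ onto $W+\mathbb Ry^0$ has norm at most $2(\eta\sqrt k+1)$, which is at most $4\eta\sqrt k$ for large $n$. Since $\|y^0+\ell\|\le(M+1)\sqrt k$,
$$|\langle\Psi_s,y\rangle|\le C\eta k.$$

On $|t|\le M+1$, the function $t\mapsto\bar m(u,t)t^2$ has derivative $O(|t|)$. Hence
$$|\Gamma(y)-\Gamma(y^0+z)|\le C(\|y\|+\|y^0+z\|)\,\|\ell+e\|\le C\eta k.$$
The function $t\mapsto(\bar m(u,t)-\bar m(u,0))t^2$ has derivative $O(t^2)$. Hence
$$\big|\Gamma(y^0+z)-\Gamma(y^0)-2\langle\Lambda y^0,z\rangle-\langle\Lambda z,z\rangle\big|\le C\|z\|_\infty(\|y^0\|^2+\|z\|^2)\le C\eta k.$$
Since $z\in V$, (19) and $\|P\Lambda P\|\le C\omega$ now give $|\Gamma(y)|\le C(\eta+\omega)k$.

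Thus the left side of (17) is at most $C(\eta+\omega)k$. Choose $\eta$, and then $c_*$, so that $C(\eta+\omega)\le\mu\delta^2/4$ and the earlier restrictions on $\omega$ hold. By (18), this proves (17). Hence (15) and Theorem 1 follow. ∎

## 6. S- and MM-estimators, and Huber's loss

### Proof of Corollary 2

Let $\rho_0,\rho_1$ be bisquare losses, that is, of the form $1-(1-t^2/c^2)_+^3$. For $\alpha\in(0,1)$, the S-scale is
$$\hat s=\inf_\beta\ \inf\Big\{s>0:\ \frac1n\sum_i\rho_0\Big(\frac{Y_i-x_i^\top\beta}{s}\Big)\le\alpha\Big\}.$$
The S-estimator solves (1) with $\rho=\rho_0$ and this scale. The MM-estimator [22] solves (1) with $\rho=\rho_1$ and the same scale. See [20, §2].

The smoothness requirements in (A2) hold for the bisquare. By [20, Lemma 4.2], the function $t\mapsto\mathbb E\rho_j((u_1-t)/s)$ has its unique minimum at $0$ for every $s>0$, which gives (A3).

The law $F$ is a mixture of uniform laws on intervals $[-A,A]$, where $A>0$ takes arbitrarily small values with positive probability. So $\mathbb E\psi'(u_1/s)=\mathbb E[s\psi(A/s)/A]>0$. Clearly $\mathbb E\psi^2(u_1/s)>0$ as well.

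It remains to check that $\hat s$ is consistent. The map $s\mapsto\mathbb E\rho_0(u_1/s)$ is continuous and strictly decreasing from $1$ to $0$. Let $s_0$ be the point where it equals $\alpha$. By [20, Lemma 5.2], if $p/n\to0$ then $n^{-1}\sum_i\rho_0((u_i-x_i^\top\beta)/s)$ differs from its mean by $o_P(1)$, uniformly in $\beta$ and $s$. Here $p/n\le h\to0$. The infimum over $\beta$ therefore converges in probability to $\mathbb E\rho_0(u_1/s)$ for each $s$. Monotonicity in $s$ gives $\hat s\to s_0$ in probability, and Theorem 1 applies. ∎

### Proof of Theorem 3

We replace sign flips by Gaussian perturbations. Here $b=\Pr(|u_1|<\kappa)$. Put $\delta=\kappa/2$. Write the error density as $\pi f_0+(1-\pi)f_1$, where $f_0$ is uniform on $[-\delta,\delta]$ and $\pi>0$ is so small that $f_1$ is bounded below on compact sets. Let $\iota_i\in\{0,1\}$ be the mixture labels.

Given the labels, the quantile transform represents $u_i$ as an odd function of a standard Gaussian $Z_i$. In this representation $\bar u_i=\tau_{2\kappa}(u_i)$ is a $C$-Lipschitz function of $Z_i$. By (T1), the event
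$$\mathcal A'=\Big\{\sum_{i:\,\iota_i=0}x_ix_i^\top\succeq(\pi/2)I\Big\}$$
holds w.h.p. We condition on labels for which it holds.

Define $g(u,t)=\psi(u-\tau_\delta(t))-(t-\tau_\delta(t))$. It depends on $u$ only through $\bar u$. Its difference quotients lie in $[0,1]$ in the first variable and in $[-1,0]$ in the second. It equals $u-t$ when $|u|\le\delta$. So $Pg(\bar u,v)=0$ has a unique solution $\tilde v\in V$. This solution is odd in $Z$ and satisfies $\|\tilde v\|\le C\|P\psi(u)\|=O_P(\sqrt p)$.

Subtracting the equations for two values $Z,Z'$ gives
$$\tilde v'-\tilde v=QB(\bar u'-\bar u),\qquad Q=X(X^\top DX)^{-1}X^\top.\tag{20}$$
Here $B$ and $D$ are diagonal with entries in $[0,1]$, and $D_{ii}=1$ when $\iota_i=0$. So $\|Q\|\le2/\pi$, and $\tilde v_j$ is a $C\sqrt{h_j}$-Lipschitz function of $Z$.

Gaussian concentration gives $\|\tilde v_j\|_{L^q}\le C\sqrt{qh_j}$. By (6), $\|\tilde v\|_\infty\le C\omega<\delta$ w.h.p. On that event $\tilde v$ is a strict local minimizer of the true convex objective, hence its unique minimizer. This proves (i).

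For (ii), let $R=\langle w,\tilde v\rangle-b^{-1}\langle w,\psi(u)\rangle$, an odd Lipschitz function of $Z$. Let $D^0=\operatorname{diag}\psi'(u)$, and
$$H=\big\{i:\ |\tilde v_i|\ge\min\big(\delta,\big||u_i|-\kappa\big|\big)\big\}.$$
For $i\notin H$, the function $g$ is affine near $(\bar u_i,\tilde v_i)$. So for $Z'$ near $Z$ we may take $B_{ii}=D_{ii}=D^0_{ii}$ in (20). For almost every $Z$, and $Z'$ near $Z$,
$$R(Z')-R(Z)=\langle BQw-D^0w/b,\ \bar u'-\bar u\rangle.$$
Using $Qw-w/b=b^{-1}QP(bI-D)w$, we obtain
$$\|\nabla_ZR\|\le C\|P(D^0-bI)w\|+C\|w1_H\|\quad\text{a.e.}$$
The first term has second moment at most $Ch$. For the second, when $h$ is small,
$$\Pr(\mathcal A',\,i\in H)\le\Pr(\mathcal A',\,|\tilde v_i|\ge h^{1/3})+\Pr\big(\big||u_i|-\kappa\big|\le h^{1/3}\big)\le Ch^{1/3}.$$
The Gaussian Poincaré inequality gives $\mathbb E[1_{\mathcal A'}R^2]\le Ch^{1/3}$. Lindeberg's theorem finishes the proof. ∎

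## 7. Proof of Theorem 4

In this section $X$ is not normalized, $\beta_0=0$, and $m\to\infty$ through even integers.

**(a)** Let $q=\Pr(u_1>\kappa+1)$ and $p=\lceil q^{-3m}\rceil$. Take a one-way layout with $m$ copies of each row $e_j^\top$, $j\le p$. Add one row $\epsilon(1,\dots,1)$, with error $u_0$, where $0<\epsilon\le p^{-1/2}$. Then $X^\top X\succeq mI$, so $h\le1/m\le2p/n$ and $h\log p=O(1)$. Let $a=(1,\dots,1)^\top$.

The loss $L_j$ of cell $j$ is minimized on an interval $[c_j-l_j,c_j+l_j]$, which lies between the smallest and largest errors of that cell. The pairs $(c_j,l_j)$ are i.i.d., with $\mathbb Ec_j=0$, $\mathbb Ec_j^2\le m$ and $\mathbb El_j^2\le m$. If half the errors of the cell exceed $\kappa+1$ and the others are below $-\kappa-1$, then $l_j\ge1$. Hence $\mathbb El_j\ge q^m$.

Fix $m$ and errors with $u_0\ne0$, and let $\epsilon\downarrow0$. All minimizers stay in a bounded set, since the $L_j$ are coercive. They satisfy
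$$L_j'(\hat\beta_j)=\epsilon\,\psi(u_0-\epsilon a^\top\hat\beta).$$
The right side tends to zero and eventually has the sign of $u_0$. So $\hat\beta_j\to c_j+\operatorname{sign}(u_0)\,l_j$, uniformly over minimizers. The single extra observation breaks every tie in the same direction.

We may therefore choose a deterministic $\epsilon=\epsilon_m$ such that, with probability at least $1-1/m$, every minimizer satisfies
$$\Big|a^\top\hat\beta-\sum_jc_j-\operatorname{sign}(u_0)\sum_jl_j\Big|\le1.$$
Both sums are within $O_P(\sqrt{pm})$ of their means, and $\sqrt{pm}/(p\,\mathbb El_1)\le\sqrt m\,q^{m/2}\to0$. Thus
$$\frac{a^\top\hat\beta}{p\,\mathbb El_1}-\operatorname{sign}(u_0)\to0\quad\text{in probability}.$$
Finally, $\nu_a\le\sqrt{p/m}=o(p\,\mathbb El_1)$. The convergence of types theorem excludes a non-degenerate normal limit under any normalization.

**(b)** Normalize $\rho(0)=0$ and $\sup\rho=1$. Choose $\theta,A>0$ such that, for all $s\in[s_0/2,2s_0]$, we have $\rho(t/s)\le0.1$ when $|t|\le\theta$ and $\rho(t/s)\ge0.9$ when $|t|\ge A$. Let $q=\Pr(2A\le u_1\le2A+\theta)$ and $p=\lceil q^{-3m}\rceil$.

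Cell $j$ has $m$ rows $e_j^\top$ and $2m$ *light* rows $e_j^\top/p$. Again $X^\top X\succeq mI$, so $h\le1/m=3p/n$ and $h\log p=O(1)$.

Call a cell *exceptional* if the errors of all its light rows lie in $[2A,2A+\theta]$. The number $N$ of exceptional cells is binomial with mean $pq^{2m}\to\infty$. Suppose $\hat s\in[s_0/2,2s_0]$. In an exceptional cell, $\beta_j=2Ap$ has loss at most $1.2m$, while every $|\beta_j|\le Ap$ has loss at least $1.8m$. So $|\hat\beta_j|>Ap$ in every exceptional cell.

Choose $a$ uniformly from $\{\pm1\}^p$, independently of the data. By the Erdős–Littlewood–Offord inequality, the conditional probability that $|a^\top\hat\beta|\le Ap$ is at most $2^{-N}\binom N{\lfloor N/2\rfloor}=O(N^{-1/2})$. By Fubini's theorem, some deterministic sequence $a$ has $\Pr(|a^\top\hat\beta|\le Ap)\to0$. Since $\nu_a\le\sqrt{p/m}$, the claim follows. ∎

**Remark.** Continuity of $\psi$ is essential in Theorems 1 and 3. For $\rho(t)=|t|$, the interval in (a) is the gap between the two middle order statistics, so $\mathbb El_j\asymp1/m$ and $\mathbb E(c_j^2+l_j^2)=O(1/m)$. The same argument, with subgradients, gives the two-point limit as soon as $p/m\to\infty$. So least absolute deviations can fail on balanced designs whenever $p^2/n\to\infty$.

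## References

1. K. Ball. Volumes of sections of cubes and related problems. *Lecture Notes in Math.* 1376 (1989), 251–260.
2. S. Boucheron, O. Bousquet, G. Lugosi, P. Massart. Moment inequalities for functions of independent random variables. *Ann. Probab.* 33 (2005), 514–560.
3. S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.
4. K. Clarkson, R. Wang, D. Woodruff. Dimensionality reduction for Tukey regression. arXiv:1905.05376.
5. L. Davies. The asymptotics of S-estimators in the linear regression model. *Ann. Statist.* 18 (1990), 1651–1675.
6. M. Dereziński, M. Warmuth. Unbiased estimates for linear regression via volume sampling. *NeurIPS*, 2017.
7. D. Donoho, A. Montanari. High dimensional robust M-estimation: asymptotic variance via approximate message passing. *Probab. Theory Related Fields* 166 (2016), 935–969.
8. N. El Karoui, D. Bean, P. Bickel, C. Lim, B. Yu. On robust regression with high-dimensional predictors. *Proc. Natl. Acad. Sci. USA* 110 (2013), 14557–14562.
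9. P. J. Huber. Robust regression: asymptotics, conjectures and Monte Carlo. *Ann. Statist.* 1 (1973), 799–821.
10. P. J. Huber. *Robust Statistics*. Wiley, 1981.
11. A. Jambulapati, J. R. Lee, Y. P. Liu, A. Sidford. Sparsifying generalized linear models. arXiv:2311.18145.
12. D. Karger. Global min-cuts in RNC, and other ramifications of a simple min-cut algorithm. *SODA*, 1993.
13. M. Ledoux, M. Talagrand. *Probability in Banach Spaces*. Springer, 1991.
14. L. Lei, P. Bickel, N. El Karoui. Asymptotics for high dimensional regression M-estimates: fixed design results. arXiv:1612.06358.
15. S. X. Liu, T. Adhikari, P. Pandit. Precise asymptotics of non-convex M-estimators. arXiv:2611.30798.
16. C. Louart. A central limit theorem for regularized M-estimators. arXiv:2608.15034.
17. E. Mammen. Asymptotics with increasing dimension for robust regression with applications to the bootstrap. *Ann. Statist.* 17 (1989), 382–400.
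18. A. Montanari, B. Saeed. Topological trivialization in non-convex empirical risk minimization. arXiv:2602.14969.
19. S. Portnoy. Asymptotic behavior of M-estimators of $p$ regression parameters when $p^2/n$ is large. II. Normal approximation. *Ann. Statist.* 13 (1985), 1403–1417.
20. E. Smucler. Asymptotic statistical properties of redescending M-estimators in linear models with increasing dimension. arXiv:1612.05951.
21. J. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12 (2012), 389–434.
22. V. J. Yohai. High breakdown-point and high efficiency robust estimates for regression. *Ann. Statist.* 15 (1987), 642–656.
23. V. J. Yohai, R. A. Maronna. Asymptotic behavior of M-estimators for the linear model. *Ann. Statist.* 7 (1979), 258–268.
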